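\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale=0.78]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{define}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Two-phase Stokes cones]{Two-phase Stokes cones and sharp partial regularity for free boundaries in a gravity field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35R35; Secondary 35B44, 35Q35, 76B55}
\keywords{Free boundary; Two-phase problem; Stagnation point; Singularity; Regularity.}

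\begin{document}

\begin{abstract}
We consider the two-phase Bernoulli problem with transition condition $|\nabla u^+|^2-|\nabla u^-|^2=x_n$. In the plane it describes the interface between two inviscid fluids of different densities under gravity. We ask whether an interface between two moving phases can have a singularity of Stokes type, and show that the answer depends on the dimension. If both phases are non-tangentially accessible, the interface of a variational solution is analytic outside a closed set of dimension at most $n-3$, which is empty in the plane. No minimality, monotonicity or Bernstein estimate is assumed. We then construct in $\R^3$ a solution, homogeneous of degree $3/2$, whose interface is a saddle-shaped cone over an analytic Jordan curve.

Thus the two phases can stagnate simultaneously on such an interface exactly when $n\ge3$, and the bound $n-3$ is attained in each of these dimensions.
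\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Two-phase free boundaries under gravity}

The crest of an extreme water wave is a stagnation point at which the surface has a corner of $120^\circ$. This was conjectured by Stokes and proved by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{P}. If the air is replaced by a second moving fluid, the corresponding event is a \emph{double stagnation point}, where both velocities vanish. Such points appear as a possible end of branches of internal waves \cite{CWW1}. In this paper we decide, in every dimension, whether they can occur on a non-degenerate interface, and how large the singular set can be.

\subsection{Formulation of the problem}

Let $D\subset\R^n$ be open, $n\ge2$, and let $q$ be an affine function, called the \emph{weight}. We study
\begin{equation}\label{P}
\begin{cases}
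\Delta u=0 & \text{in } \Omega^\pm=\{\pm u>0\},\\
|\nabla u^+|^2-|\nabla u^-|^2=q & \text{on } \Gamma=\{u=0\},
\end{cases}
\end{equation}
where $u^\pm=\max\{\pm u,0\}$. A nonconstant weight can be normalized to $q=x_n$. We call $\{q=0\}$ the \emph{stagnation level}, since only there can both gradients vanish.

\subsection{Physical background}

Consider two steady, incompressible, irrotational plane flows with densities $\rho^\pm$ and velocities $U^\pm$. Scale the stream functions so that $|\nabla u^\pm|^2=\rho^\pm|U^\pm|^2$. Bernoulli's law states that $\frac12|\nabla u^\pm|^2+P^\pm+\rho^\pm gx_2$ equals a constant $Q^\pm$. Continuity of the pressure then gives \eqref{P} with
\[
q=2(Q^+-Q^-)+2(\rho^--\rho^+)gx_2 .
\]
The same planar equations describe a conducting fluid under a dielectric gas \cite{DZ}.

For $n\geq3$ the function $u$ is not a stream function. Problem \eqref{P} is then the two-phase version of the $n$-dimensional model studied in \cite{VW,DPY}. For $n=3$ it also expresses the balance of electrostatic and hydrostatic pressure on a grounded, tensionless sheet between two dielectric liquids.

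\subsection{Variational approach}

Problem \eqref{P} is the Euler--Lagrange equation of $\int(|\nabla u|^2+q\chi_{\{u>0\}})\,dx$. For weights bounded away from zero, the regularity theory is due to Alt, Caffarelli and Friedman \cite{ACF} and Caffarelli \cite{C}; see also De Silva, Ferrari and Salsa \cite{DFS}. Branch points were treated by De Philippis, Spolaor and Velichkov \cite{DPSV}.

V\u arv\u aruc\u a and Weiss \cite{VW} developed the blow-up analysis of one-phase stagnation points. Du and Ji \cite{DJ} studied a planar model with two fluids and a cavity, in which $q$ is constant on the common interface. Under a strong Bernstein estimate, their Theorem~B excludes double stagnation. For a density jump in the plane, Chen, Walsh and Wheeler \cite{CWW2} excluded double stagnation for monotone Lipschitz limits of internal bores.

As in these papers, we work with critical points rather than minimizers. Our geometric hypothesis is non-tangential accessibility (NTA, see Appendix A). It holds for every interface which is locally the image of a hyperplane under a bi-Lipschitz map of $\R^n$. In particular, overhanging interfaces are allowed.

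\begin{define}\label{def}
A \emph{configuration} in $D$ with weight $q$ consists of a function $u\in C(D)\cap W^{1,2}_{\rm loc}(D)$ and disjoint open sets $\Omega^\pm\subset D$ with the following properties.

(1) The set $\Gamma=D\setminus(\Omega^+\cup\Omega^-)$ is the boundary in $D$ of both $\Omega^+$ and $\Omega^-$. Near each point of $\Gamma$, each of $\Omega^\pm$ agrees with an NTA domain.

(2) The function $u$ vanishes on $\Gamma$, and $\pm u$ is nonnegative and harmonic in $\Omega^\pm$.

(3) With $\chi=\chi_{\Omega^+}$, every $X\in C_c^1(D;\R^n)$ satisfies
\begin{equation}\label{S}
\int_D\big(|\nabla u|^2\dv X-2\nabla u\cdot DX\,\nabla u+\chi\dv(qX)\big)\,dx=0 .
\end{equation}
We call $u$ a \emph{variational solution} if both phases move, that is, $\pm u>0$ in $\Omega^\pm$.
\end{define}

A point of $\Gamma$ is \emph{regular} if, near it, $\Gamma$ is an analytic hypersurface and $u^\pm$ are analytic up to $\Gamma$. For a variational solution, Hopf's lemma shows that neither gradient vanishes at such a point. The other points of $\Gamma$ form the relatively closed \emph{singular set} $\Sigma$.

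\subsection{Analysis on the stagnation point}

On the stagnation level, \eqref{P} is invariant under $u\mapsto r^{-3/2}u(r\,\cdot)$. In the plane, a phase of a $\frac32$-homogeneous solution is a sector of $120^\circ$, and two such sectors cannot fill the plane.

In $\R^3$ one needs instead a curve which divides the sphere into two domains, both with first Dirichlet eigenvalue $15/4$. Many curves do this. The difficulty is that the two eigenfunctions must also satisfy the transition condition at every point of the curve. There is no axisymmetric example, because one of two complementary caps has eigenvalue at most $2$. So the problem does not reduce to an ordinary differential equation, and it contains no small parameter.

\subsection{Main results and the organization of this paper}

\begin{thmA}[Partial regularity]
Let $q\not\equiv0$ be affine, and let $u$ be a variational solution of \eqref{P} in $D\subset\R^n$.

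{\bf (1) (Size of the singular set)} The set $\Sigma$ is empty if $n=2$, is discrete if $n=3$, and has Hausdorff dimension at most $n-3$ if $n\geq4$.

{\bf (2) (Asymptotics at stagnation points)} If $x^0\in\Sigma$ and $q(x^0)=0$, then there are $c,C>0$ such that, for both signs and all small $r$,
\[
c\,r^{3/2}\le\sup_{B_r(x^0)}u^\pm\le C\,r^{3/2}.
\]
Every sequence $r_k\to0$ has a subsequence along which $r_k^{-3/2}u(x^0+r_kx)$ converges to a $\frac32$-homogeneous variational solution in $\R^n$.
\end{thmA}

Our main result is that such singular points exist.

\begin{thmB}[Two-phase Stokes cone]
There is a variational solution $u$ of \eqref{P} in $\R^3$, with $q=x_3$, having the following properties.

{\bf (1) (Singular profile)} The function $u$ is homogeneous of degree $3/2$, the interface $\Gamma$ is the cone over an analytic Jordan curve in the unit sphere, and $\Sigma=\{0\}$. In particular $c|x|\le|\nabla u|^2\le C|x|$ in both phases.

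{\bf (2) (Saddle shape)} The function $u$ is even in $x_1$ and in $x_2$, and
\[
u(x_2,x_1,-x_3)=-u(x),\qquad x_1\partial_1u\ge0\ge x_2\partial_2u .
\]
Regarded as a function on $\R^n$, $n\geq 3$, it has singular set $\{0\}\times\R^{n-3}$. Hence Theorem A is sharp in every dimension.
\end{thmB}

\begin{rem}
The planar case of Theorem A is close to the analysis in \cite{CWW2} and to \cite[Theorem B]{DJ}. Theorem B shows that the absence of double stagnation is a two-dimensional phenomenon.

For $q\equiv0$ solutions are harmonic. There the bound $n-3$ is due to Badger, Engelstein and Toro \cite{BET}, and it is attained by Lewy's harmonic polynomials. For one-phase cones in $\R^3$ without gravity, see \cite{HKM}.
\end{rem}

\begin{rem}
Some hypothesis on the phases is needed in Theorem A. In the plane, take a Stokes corner flow in $\{x_2>0\}$ and extend it oddly in $x_2$. Let $\chi=1$ exactly on $\{u>0\}\cup\{u=0,\ x_2<0\}$. Then \eqref{S} holds with $q=x_2$, but the moving phases are separated by stagnant wedges. The cone of Theorem B has no stagnant region. We do not know whether it is a graph over $\{x_3=0\}$, or whether it is unique.
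\end{rem}

Section 2 proves Theorem A by a monotonicity formula and dimension reduction. Section 3 proves Theorem B. There we minimize the potential energy among partitions of the sphere, subject to an eigenvalue bound and to monotonicity in two horizontal directions. Because gravity is invariant under horizontal translations, Hopf's lemma shows that the monotonicity constraint is inactive. This argument gives no information on the stagnation level, which we analyze separately. Appendix A states the known results we use, and Appendix B shows that the Stokes wedge is not the minimizer.

\section{The regular analysis}

\subsection{Monotonicity formula}

Let $u$ be a configuration. As $u$ is continuous, and harmonic where it is nonzero, $u^\pm$ are subharmonic and
\begin{equation}\label{energy}
\int|\nabla u|^2\eta=-\int u\,\nabla u\cdot\nabla\eta\qquad\text{for }\eta\in C_c^1(D).
\end{equation}
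Fix a center $x^0$, write $B_r=B_r(x^0)$, and for $\kappa>0$ put
\[
h(r)^2=r^{1-n}\int_{\partial B_r}u^2,\qquad
W_\kappa(x^0,r)=r^{2-n-2\kappa}\int_{B_r}\big(|\nabla u|^2+q\chi\big)-\kappa\,\frac{h(r)^2}{r^{2\kappa}} .
\]
By subharmonicity, $\sup_{B_r}|u|\le Ch(2r)$. The next formula is that of Weiss \cite{W} and of \cite{VW}.

\begin{prop}[Monotonicity formula]\label{mono}
For a.e.\ $r$,
\begin{align*}
\frac{d}{dr}W_\kappa(x^0,r)={}&2r^{2-n-2\kappa}\int_{\partial B_r}\Big(\partial_ru-\frac{\kappa u}{r}\Big)^2\\
&+r^{1-n-2\kappa}\int_{B_r}\chi\,\big((x-x^0)\cdot\nabla q-(2\kappa-2)q\big).
\end{align*}
The last term is bounded if $\kappa=1$. It vanishes if $\kappa=3/2$ and $q(x^0)=0$, or if $q\equiv0$.
\end{prop}

\begin{proof}
Radial fields in \eqref{S} give
\[
\int_{B_r}\Big((n-2)|\nabla u|^2+\chi\big(nq+(x-x^0)\cdot\nabla q\big)\Big)
=r\int_{\partial B_r}\big(|\nabla u|^2-2(\partial_ru)^2+q\chi\big),
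\]
and \eqref{energy} gives $\int_{B_r}|\nabla u|^2=\int_{\partial B_r}u\,\partial_ru$. Differentiate $W_\kappa$ and insert these identities.
\end{proof}

\subsection{Blow-up analysis}

Let $x^0\in\Gamma$, $r_k\to0$ and $c_k>0$. Then $v_k=u(x^0+r_kx)/c_k$ is a configuration with weight $r_k^2q(x^0+r_kx)/c_k^2$. Suppose that $v_k$ is locally bounded and that the weights converge. By (A1) in Appendix A, a subsequence converges locally uniformly, together with its phases. By \eqref{energy} the convergence is strong in $W^{1,2}_{\rm loc}$. The limit is therefore a configuration $(v,\Omega_\infty^\pm)$ in $\R^n$. Its phases are connected, so in each of them $v$ either has a strict sign or vanishes identically.

\begin{lem}\label{blow}
Let $x^0\in\Gamma$. Let $\kappa=1$, or let $\kappa=3/2$ and $q(x^0)=0$.

{\rm(a)} If $h(r)=O(r^\kappa)$, then $W_\kappa(x^0,0+)$ is finite, and every limit of $r_k^{-\kappa}u(x^0+r_kx)$ is $\kappa$-homogeneous.

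{\rm(b)} If $h(r_k)/r_k^\kappa\to\infty$, then a subsequence of $u(x^0+r_kx)/h(r_k)$ converges to a configuration $v$ with weight $0$ and $|v|\le C(1+|x|)^\kappa$. Both phases of $v$ move.
\end{lem}

\begin{proof}
(a) The function $W_\kappa+Cr$ is nondecreasing and bounded. Integrate Proposition \ref{mono} between two fixed multiples of $r_k$ to obtain $x\cdot\nabla v=\kappa v$.

(b) Since $W_\kappa$ is bounded above for small $r$,
\[
\frac{d}{dr}\frac{h^2}{r^{2\kappa}}=\frac2r\Big(W_\kappa-r^{2-n-2\kappa}\int_{B_r}q\chi\Big)\le\frac Cr .
\]
Hence $\limsup_k h(Rr_k)/h(r_k)\le R^\kappa$ for $R\geq1$. This gives convergence and the growth bound. The weights tend to zero, and $\int_{\partial B_1}v^2=1$.

Suppose that $v$ vanishes near some point $y$. By Proposition \ref{mono}, $W_\sigma(y,r)\ge0$ for $v$ and all $r,\sigma>0$. That is, $r\int_{B_r(y)}|\nabla v|^2\ge\sigma\int_{\partial B_r(y)}v^2$. Letting $\sigma\to\infty$ gives $v\equiv0$, a contradiction.
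\end{proof}

\begin{lem}\label{ball}
Suppose that an open ball on which $u\neq0$ touches $\Gamma$ at $x^0$. Let $\nu$ be its normal at $x^0$, taken inward if $u>0$ in the ball and outward otherwise. Then along a sequence $r_k\to0$,
\[
u(x^0+r_kx)/r_k\to a(x\cdot\nu)^+-b(x\cdot\nu)^-,\qquad a,b\ge0,\quad a^2-b^2=q(x^0).
\]
\end{lem}

\begin{proof}
We may assume that $u>0$ in the ball. An exterior barrier gives $u^-\le C|x-x^0|$, which excludes Lemma \ref{blow}(b) for $\kappa=1$. So there is a $1$-homogeneous limit $v$. By Hopf's lemma it is positive in $\{x\cdot\nu>0\}$. Green's identity on the hemisphere, applied to $v$ and $x\cdot\nu$, shows that $v=0$ on $\{x\cdot\nu=0\}$. Since $\Omega^+_\infty$ is connected, the phases are the two half-spaces. Thus $v$ has the stated form, and \eqref{S} gives $a^2-b^2=q(x^0)$.
\end{proof}

Consequently, variational solutions are viscosity solutions. In particular they have the following comparison property.

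\begin{itemize}
\item[(C)] Let $\beta_\pm>0$, and let $\Phi$ be $C^2$ with $\Delta\Phi(x^0)>0$. If $\Phi(x^0)=0$, assume also that $\nabla\Phi(x^0)\ne0$ and $(\beta_+^2-\beta_-^2)|\nabla\Phi(x^0)|^2>q(x^0)$. Then $\beta_+\Phi^+-\beta_-\Phi^-$ does not touch $u$ from below at $x^0$. The same holds for $-u$ with weight $-q$.
\end{itemize}

\begin{lem}\label{linear}
The limit $v$ in Lemma \ref{blow}(b) is a nonzero linear function.
\end{lem}

\begin{proof}
Suppose that $v$ is not superharmonic. Then there are a closed ball and a quadratic polynomial $\phi$ with $\Delta\phi>0$, such that $v-\phi$ attains its minimum over the ball only in the interior. After a small perturbation, $\phi$ has a single critical point, which is not in the nowhere dense set $\{v=0\}$. For small $\delta>0$ and a suitable $t$, the function $(1+\delta)(\phi+t)^+-(\phi+t)^-$ touches $v$ from below at an interior point. This contradicts (C). The same argument applies to $-v$. So $v$ is harmonic, and Liouville's theorem applies.
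\end{proof}

\subsection{Flatness implies regularity}

Away from the stagnation level we use the flatness theorem (A3), applied to $u$ if $q>0$ and to $-u$ if $q<0$. It requires a Lipschitz bound, which we obtain as follows. Let $y\in\Omega^+$, and apply Lemma \ref{ball} at a nearest point of $\Gamma$. Harnack's inequality and Hopf's barrier give $a\ge c\,u(y)/\dist(y,\Gamma)$. The monotonicity formula of \cite{ACF} bounds $ab$, and $a^2-b^2=q$. Hence $u(y)\le C\dist(y,\Gamma)$, and likewise in $\Omega^-$. The resulting local Lipschitz constant depends only on bounds for $u$ and $q$.

Theorem (A3) does not allow the weight to change sign. For that case we adapt De Silva's method \cite{DS}.

\begin{prop}[$\eps$-regularity]\label{flat}
There is $\eps_0(n)>0$ with the following property. Let $u\in C(B_1)$ be harmonic in $\{u\ne0\}$ and satisfy {\rm(C)}. Suppose that $|q|\le\eps_0$ and $|u-x\cdot e|\le\eps_0$ in $B_1$, for a unit vector $e$. Then every zero of $u$ in $B_{1/2}$ is regular.
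\end{prop}

\begin{proof}
We claim that there are $\rho,\delta,C>0$, depending only on $n$, such that the following holds. Suppose that $u(0)=0$, $a,b\in[\frac12,2]$, $\eps\le\delta$, and
\begin{equation}\label{iter}
a^2-b^2=q(0),\quad |q(0)|\le\delta,\quad|\nabla q|\le\delta\eps,\quad
\Big|\frac{u^+}a-\frac{u^-}b-x\cdot e\Big|\le\eps\ \text{ in }B_1 .
\end{equation}
Then $u(\rho x)/\rho$ satisfies \eqref{iter} with $\eps/2$ in place of $\eps$, after changing $a,b,e$ by at most $C\eps$.

Consider a sequence satisfying \eqref{iter} with $\delta\to0$ and, after rotation, a fixed $e$. Put $v=u^+/a-u^-/b$ and $w=(v-x\cdot e)/\eps$. Then $|w|\le1$, and $w$ is harmonic in $\{|x\cdot e|>\eps\}$. Along a subsequence, the upper and lower half-relaxed limits $w^*$ and $w_*$ therefore agree off $\{x\cdot e=0\}$.

Suppose that $w_*-\phi$ has a strict minimum at the center of a closed ball on which $\phi$ is smooth and $\Delta\phi>0$. Let
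\[
\Phi=x\cdot e+\eps(\phi+t),\qquad V=(1+K\delta\eps)\Phi^+-\Phi^- ,
\]
and increase $t$ until $V$ touches $v$ from below in this ball. The value of $t$ stays bounded and $V-\Phi=o(\eps)$. So the contact point is interior far along the sequence. Since $|\nabla\Phi|^2=1+O(\eps)$, a large fixed $K$ gives
\[
\big(a^2(1+K\delta\eps)^2-b^2\big)|\nabla\Phi|^2\ge q(0)-C_\phi\delta\eps+\tfrac14K\delta\eps>q .
\]
This contradicts (C). Thus $w_*$ is superharmonic, and similarly $w^*$ is subharmonic. They agree almost everywhere, so the mean value inequalities give $w^*\le w_*$. Hence $w$ converges locally uniformly to a harmonic function $w_0$, with $|w_0|\leq1$ and $w_0(0)=0$.

Set $\ell=e+\eps\nabla w_0(0)$, $e'=\ell/|\ell|$, $b'=b|\ell|$, and $a'=(q(0)+b'^2)^{1/2}=a|\ell|+O(\delta\eps)$. Then
\[
|u^+/a'-u^-/b'-x\cdot e'|\le(C\rho^2+o(1))\,\eps\qquad\text{in }B_\rho .
\]
This proves the claim for $\rho$ small.

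If $\eps_0$ is small, the claim can be iterated at every zero in $B_{3/4}$, starting from radius $1/4$. At each such zero we obtain a two-plane expansion with uniform error $O(r^{1+\alpha})$, slopes close to $1$, and $a^2-b^2=q$. Hence the zero set is a $C^{1,\alpha}$ graph on which \eqref{P} holds classically. Analyticity follows from (A4).
\end{proof}

\subsection{The singular set}

Let $u$ be as in Theorem A. For $x^0\in\Sigma$, put $\kappa=1$ if $q(x^0)\neq0$ and $\kappa=3/2$ if $q(x^0)=0$. A \emph{blow-up} at $x^0$ is a limit of $r_k^{-\kappa}u(x^0+r_kx)$.

\begin{prop}\label{growth}
Let $x^0\in\Sigma$. Then $h(r)=O(r^\kappa)$, and every blow-up is nonzero and $\kappa$-homogeneous. If $\kappa=3/2$, then $\sup_{B_r(x^0)}u^\pm\ge cr^{3/2}$ for both signs. No blow-up is invariant along an $(n-2)$-dimensional subspace.
\end{prop}

\begin{proof}
If $h(r)/r^\kappa$ were unbounded, Lemma \ref{linear} and Proposition \ref{flat} would make $x^0$ regular. So Lemma \ref{blow}(a) applies.

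\emph{Case 1: $\kappa=1$.} If a blow-up vanished, \eqref{S} would give $q(x^0)\nabla\chi_{\Omega_\infty^+}=0$. This is impossible, since both limit phases are nonempty. If a blow-up depends on only two variables, a moving phase is a wedge of opening $\pi$. Then $\Gamma$ is flat at some small scale, and $x^0$ is regular by (A3).

\emph{Case 2: $\kappa=3/2$.} Normalize $x^0=0$ and $q=x_n$, and let $m(r)=\sup_{B_r}u^-$. Suppose that $\liminf_{r\to0} m(r)/r^{3/2}=0$. Choose $r_k\to0$ such that this quotient tends to zero along $r_k$, and attains at $r_k$ its minimum over $[r_k,r_0]$. The corresponding blow-up $v$ has $v^-\equiv0$. By (A1), $u^-(r_kx)/m(r_k)$ subconverges to a positive harmonic function $U$ in $\Omega^-_\infty$ which vanishes on the boundary. By the choice of $r_k$,
\begin{equation}\label{U}
\sup_{B_R}U\ge R^{3/2}\qquad\text{for }R\ge1 .
\end{equation}

We show that $\Omega_\infty^-$ contains one of the half-spaces $\{\pm x_n>0\}$. If $v\equiv0$, this follows from \eqref{S}, which gives $x_n\nabla\chi_{\Omega_\infty^+}=0$. Suppose that $v\not\equiv0$. A positive harmonic function in a half-space grows at most linearly along the normal, so $\Omega_\infty^+$ does not contain $\{x_n<0\}$. If it met this half-space, a ball in $\Omega^+_\infty$ would touch the interface at a point with $x_n<0$. Lemma \ref{ball} would then give $a^2=x_n<0$. Hence $\{x_n<0\}\subset\Omega^-_\infty$.

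It follows that $U(\pm Re_n)\le CR$ for the corresponding sign. By (A1), $\sup_{B_R}U\le CR$, which contradicts \eqref{U}. For $u^+$, apply this argument to $-u(x',-x_n)$.

Both phases of every blow-up therefore move. If a blow-up depended on only two variables, its phases would be two complementary wedges of opening $2\pi/3$. This is absurd.
\end{proof}

\begin{proof}[Proof of Theorem A]
Proposition \ref{growth} gives (2), and also (1) for $n=2$.

Let $n\ge4$. Let $\Sigma'$ be either $\Sigma\cap\{q=0\}$ or $\Sigma\cap\{q\ne0\}$, and put $M(x)=W_\kappa(x,0+)$ on $\Sigma'$. Suppose that the hypothesis of (A5), with $d=n-3$, fails at $x^0\in\Sigma'$. Then there are $r_k\to0$ and $x_k^j\in\Sigma'$, $1\le j\le n-2$, such that $M(x_k^j)\to M(x^0)$ and the vectors $(x_k^j-x^0)/r_k$ converge to linearly independent vectors $y^j$. For fixed $R$ and small $\rho$, Proposition \ref{mono} gives
\[
\limsup_k\big(W_\kappa(x_k^j,Rr_k)-M(x^j_k)\big)\le W_\kappa(x^0,\rho)+C\rho-M(x^0).
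\]
The right side tends to $0$ with $\rho$. So the blow-up along $r_k$ is homogeneous about each $y^j$, as well as about $0$. It is therefore invariant along every $y^j$, contrary to Proposition \ref{growth}. Thus $\dim\Sigma'\le n-3$.

Let $n=3$, and suppose that singular points $x_k\ne x^0$ converge to $x^0\in\Sigma$. Put $r_k=|x_k-x^0|$. Let $v$ be the limit of the rescalings $v_k$, and let $y=\lim(x_k-x^0)/r_k$. As $v$ is homogeneous, limits of its rescalings at $y$ are invariant along $y$.

If the weight of $v$ vanishes at $y$, then $\kappa=3/2$ and $v$ is a variational solution. By Proposition \ref{growth}, $y$ is regular for $v$. So $v$ is differentiable at $y$ with nonzero gradient, and Proposition \ref{flat} applies to $v_k$ in a fixed small ball about $y$.

If the weight does not vanish at $y$, apply Lemma \ref{blow} to $v$ at $y$ with exponent $1$. By Lemma \ref{linear}, or by the argument of Case 1 above, the interface of $v$ is arbitrarily flat at suitable small scales about $y$. Then (A3) applies to $v_k$ in a fixed ball about $y$.

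In both cases $x_k$ is regular for large $k$, a contradiction.
\end{proof}

\section{The singular cone}

Let $\Sp$ be the unit sphere of $\R^3$, and put
\[
\lambda=\tfrac{15}4,\qquad T(x_1,x_2,x_3)=(x_2,x_1,-x_3),\qquad p=(1,1,0)/\sqrt2 .
\]
The map $T$ is the rotation by $\pi$ about $p$. We identify subsets of $\Sp$ with cones, and functions on $\Sp$ with their $\frac32$-homogeneous extensions. Harmonicity then means $(\Delta_\Sp+\lambda)u=0$. On the upper hemisphere we use the chart $y=(x_1/x_3,x_2/x_3)$.

\subsection{A minimization problem on the sphere}

Let $f:(0,\infty)\to[0,\infty]$ be nondecreasing and left-continuous, and put $f(0)=f(0+)$. Define the open sets
\[
\cA_f=\{|y_2|<f(|y_1|)\},\qquad \cB_f=\{|y_2|>f(|y_1|+)\},\qquad
E_f=\operatorname{int}\overline{\cA_f\cup T\cB_f}.
\]
Then $TE_f=\Sp\setminus\overline{E_f}$, and both sets have area $2\pi$. Let $\Lambda(f)$ be the least Rayleigh quotient of a function in $W^{1,2}(\Sp)$ vanishing a.e.\ outside $E_f$. We minimize
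\begin{equation}\label{min}
G(f)=\int_{E_f}x_3=2\int_{\cA_f}x_3-\pi\qquad\text{subject to}\qquad f(0)>0,\quad\Lambda(f)\le\lambda .
\end{equation}
The function $f\equiv\sqrt3$ satisfies the constraints. Indeed, $\cA_f$ is then the Stokes wedge of opening $120^\circ$, whose first eigenvalue is $\lambda$.

\begin{prop}\label{exist}
Problem \eqref{min} has a minimizer $f$. It satisfies $f(0)<\infty$ and $f\not\equiv\sqrt3$.
\end{prop}

\begin{proof}
By Helly's theorem, a minimizing sequence $f_k$ subconverges to some $f$ at its points of continuity. Then $\chi_{E_{f_k}}\to\chi_{E_f}$ a.e. Normalized minimizers $\varphi_k$ of the Rayleigh quotients subconverge weakly to some $\varphi\neq0$. This function vanishes a.e.\ outside $E_f$ and has quotient at most $\lambda$. It remains to prove that $f(0)>0$.

If $f(0)=0$, then $f_k(0)\to0$. The lower half of the circle $\{x_1=0\}$ lies in $T\cA_{f_k}$. Its upper half lies in $\cB_{f_k}$, apart from the shrinking arc $|y_2|\le f_k(0)$. So $\varphi$ has zero trace on this circle. Its restriction to one of the hemispheres $\{\pm x_1>0\}$ then has quotient at most $\lambda$, and vanishes outside a set of area $\pi$. By the Faber--Krahn inequality, a cap of radius $\pi/3$ has first eigenvalue at most $\lambda$. This is false, because such a cap is strictly contained in the Stokes wedge.

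Finally, $G(\infty)>G(\sqrt3)$, and $f\equiv\sqrt3$ is not a minimizer by Lemma \ref{wedge}.
\end{proof}

Fix a minimizer and drop the index $f$. The set $\cA$ is connected, and $\cB$ has at most two components. In two dimensions a connected open set is not thin at any of its boundary points. Hence a function in $W^{1,2}(\Sp)$ which vanishes a.e.\ on $TE$ vanishes quasi-everywhere on $\overline{TE}$, and belongs to $W_0^{1,2}(E)$; see \cite{AH}. So $\Lambda(f)$ is the first Dirichlet eigenvalue of $E$.

Let $\Omega^+$ be the component of $E$ containing $\cA$, and let $\Omega^-=T\Omega^+$. There are two possibilities.
\begin{itemize}
\item \emph{The coupled case:} $E$ meets the equator. Then $\Omega^+=E$.
\item \emph{The detached case:} $E$ does not meet the equator. Then $\Omega^+=\cA$. Any other component lies in a quarter of the sphere, so has eigenvalue at least $6$.
\end{itemize}
In both cases $\Lambda(f)$ is the first eigenvalue of $\Omega^+$. Let $\varphi\geq0$ be the $L^2$-normalized eigenfunction, extended by zero. It is even in $x_1$ and $x_2$. It is continuous, since $\Sp\setminus\Omega^+$ is a finite union of nondegenerate continua.

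Let $\gamma=\partial\cA\cap\{y_1>0,\,y_2>0\}$ be the graph of $f$ with its jumps filled in. It starts at the \emph{tip} $(0,f(0))$ and tends to infinity in the chart. Both coordinates are nondecreasing along it, so it is a Lipschitz curve. By (A2), the boundary values $a=|\nabla\varphi|$ from $\cA$ and $b=|\nabla(\varphi\circ T)|$ from $\cB$ exist in $L^2_{\rm loc}(\gamma)$. In the detached case $b=0$.

\subsection{The transition condition}

Call a vector field in the quadrant $\{y_1,y_2>0\}$ \emph{admissible} if it has the form
\[
X=\zeta(y_1)\xi(y_2)\,\partial_{y_2}\qquad\text{or}\qquad X=\zeta(y_2)\xi(y_1)\,\partial_{y_1}.
\]
Here $0\le\xi\in C_c^\infty(0,\infty)$, and $\zeta$ is smooth, nondecreasing, and constant near $0$ and near $\infty$. No sign is imposed on $\zeta$.

Extend $X$ to $\Sp$ by the two reflections and by $T$. The extension vanishes on the equator and is smooth except at $\pm e_1,\pm e_2$. It is Lipschitz, because $\xi(y_2)\partial_{y_2}$ is induced by the Lipschitz field $x_3\xi(x_2/x_3)e_2$.

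The flow of $X$ for positive time preserves the class of sets $E_f$ with $f(0)>0$. For a field of the first type it replaces $f(y_1)$ by $\Psi_{\tau\zeta(y_1)}(f(y_1))$, where $\Psi_\tau$ is the flow of $\xi$ on $(0,\infty)$. This function is nondecreasing. For the second type, apply the same observation to the generalized inverse of $f$.

With the area density $\omega=(1+|y|^2)^{-3/2}$, put
\[
L_1(X)=\int_\gamma(a^2-b^2)\,\omega\,(X_2\,dy_1-X_1\,dy_2),\qquad
L_2(X)=\int_\gamma x_3\,\omega\,(X_2\,dy_1-X_1\,dy_2).
\]

\begin{lem}\label{mult}
We have $\Lambda(f)=\lambda$. There is $\mu\ge0$ such that $L_1(X)\le\mu L_2(X)$ for every admissible $X$, with equality if $\zeta$ is constant.
\end{lem}

\begin{proof}
Along the flow of $X$, the derivative of $G$ at time zero is $8L_2(X)$. By the Rellich identity (A2), the Rayleigh quotient of the transported function $\varphi$ has derivative $-4L_1(X)$.

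To justify this at $\pm e_1$ and $\pm e_2$, cut $X$ off in discs of radius $\rho$ about these points. As $X$ vanishes linearly there, the error is bounded by the squared $W^{1,2}$ norm of $\varphi$ on the discs, which tends to zero. If $\gamma\cap\operatorname{supp}X$ is unbounded, then one coordinate is bounded on $\gamma$, and we are in the detached case. Then $b=0$, and the identity for $\zeta\equiv1$ shows that $L_1(X)$ converges absolutely.

Composing flows adds these derivatives. By minimality, no finite sum $Y$ of admissible fields has $L_1(Y)>0>L_2(Y)$. Choose an admissible $Y_0$ with constant $\zeta$ and $L_2(Y_0)=1$. All its real multiples are admissible. The flow of $-Y_0$ decreases $G$, so $\Lambda(f)=\lambda$ and $\mu:=L_1(Y_0)\ge0$. Taking $Y=X-(L_2(X)+\eps)Y_0$ gives $L_1(X)\le\mu(L_2(X)+\eps)$ for every $\eps>0$. If $\zeta$ is constant, this applies to $-X$ as well.
\end{proof}

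In particular the extension of $\varphi$ is harmonic in the cone $\Omega^+$. It inherits the monotonicity of this cone.

\begin{lem}\label{monot}
In $\{x_1>0,\ x_2>0\}$ we have $\partial_1\varphi\ge0\ge\partial_2\varphi$.
\end{lem}

\begin{proof}
The cones $\cA$ and $T\cB$ are stable under increasing $|x_1|$ and decreasing $|x_2|$ at fixed $x_3$. This property passes to unions, closures and interiors, so $\Omega^+$ has it too.

For $t>0$ let $x^t=(2t-x_1,x_2,x_3)$, and put $Z=(\varphi(x^t)-\varphi(x))^+$ in $\{x_1>t\}$. If $Z(x)>0$, then $x^t\in\Omega^+$, and therefore $x\in\Omega^+$. Thus $Z$ is subharmonic, and it vanishes on $\{x_1=t\}$. Since $\varphi(x^t)=\varphi(x-2te_1)$, for large $R$ we have
\[
\sup_{B_R}Z\le CR^{-3/2}\|Z\|_{L^2(B_{2R})}\le CtR^{-3/2}\|\nabla\varphi\|_{L^2(B_{3R})}\le CtR^{1/2}.
\]
The Phragm\'en--Lindel\"of principle gives $Z\equiv0$. For $x_2$, use the reflection in $\{x_2=t\}$ and the opposite difference.
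\end{proof}

\begin{prop}\label{EL}
The curve $\gamma$ contains no horizontal or vertical segment. Moreover $\mu>0$, and $a^2-b^2=\mu x_3$ a.e.\ on $\gamma$.
\end{prop}

\begin{proof}
Put $\cD=a^2-b^2-\mu x_3$. It is $1$-homogeneous on the cone over $\gamma$, so its sign can be read off on the plane $x_3=1$.

\emph{Step 1.} Suppose that $\gamma\cap\{y_2=c\}$ is a nontrivial segment $I$, possibly unbounded. Let $\xi$ decrease to the indicator function of $\{c\}$ in Lemma \ref{mult}. This gives
\begin{equation}\label{seg}
\int_I\cD\,\omega\,\zeta(y_1)\,dy_1\le0\qquad\text{for every $\zeta$ as above.}
\end{equation}
The cone over $I$ lies in the plane $x_2=cx_3$, and $\partial_1\varphi$ vanishes on it. If $\partial_1\varphi\equiv0$ in $\Omega^+$, then $\Omega^+$ is a wedge of opening $120^\circ$ and $f\equiv\sqrt3$. Proposition \ref{exist} excludes this. So Lemma \ref{monot} and Hopf's lemma give $\partial_1a>0$ inside $I$. Since $\partial_1(\varphi\circ T)\le0$, we also have $\partial_1b\le0$.

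The weight is constant in the direction $e_1$. Hence $\cD$, evaluated on $x_3=1$, is strictly increasing along $I$. We can therefore choose a nondecreasing $\zeta$ with $\zeta\cD\ge0$ and $\zeta\cD\not\equiv0$ on $I$. This contradicts \eqref{seg}.

\emph{Step 2.} On a vertical segment we get $\int_I\cD\,\omega\,\zeta(y_2)\,dy_2\ge0$. Here $\partial_2\varphi\not\equiv0$, because $\varphi$ is positive at the pole and zero at the tip. As before, $\cD$ is strictly decreasing in $y_2$ along $I$. A choice of $\zeta$ with the sign of $-\cD$ gives a contradiction.

\emph{Step 3.} Both coordinates are now strictly increasing along $\gamma$. The equality in Lemma \ref{mult} then says that the measures $\cD\omega\,dy_1$ and $\cD\omega\,dy_2$ vanish. Thus $\cD=0$ a.e.

\emph{Step 4.} Suppose that $\mu=0$. By (A2), $w=\varphi-\varphi\circ T$ solves $(\Delta_\Sp+\lambda)w=0$ off the equator; the tips are removable, having zero capacity. Then $w(x)-w(x_1,x_2,-x_3)$ is a Dirichlet eigenfunction of the upper hemisphere, and it is positive at the pole. But the eigenvalues of a hemisphere are integers. Hence $\mu>0$.
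\end{proof}

We now define
\[
u=(\varphi-\varphi\circ T)/\sqrt\mu ,
\]
and from here on $a,b$ denote the boundary values of $|\nabla u^\pm|$. Thus $a^2-b^2=x_3$ on $\gamma$. By (A2), identity \eqref{S} holds with $q=x_3$ and $\chi=\chi_E$ away from the equator and the four tips.

Since $a\ge\sqrt{x_3}$, the measure $\Delta u^+$ has mass at least $c\rho^2\sqrt{x_3}$ in $B_{\rho/2}(x)$ whenever $x\in\gamma\subset\Sp$ and $\rho\le x_3/2$. Therefore
\begin{equation}\label{ND}
\sup_{B_\rho(x)}u^+\ge c\rho\sqrt{x_3}\qquad\text{for }x\in\gamma,\quad 0<\rho\le x_3/2 .
\end{equation}

\subsection{The interface near the stagnation level}

The monotonicity constraint degenerates on the equator. So far $\gamma$ might oscillate near it, the interface might contain arcs of it, or the phases might be detached. We exclude each of these possibilities.

Let $\theta$ be the longitude and let $x_3=\tanh t$. The coordinates $(\theta,t)$ are conformal. Since $|y|$ increases along $\gamma$, this curve is a graph $\theta=\Theta(t)\in(0,\pi/2)$ over an interval $0<t<t_0$, with $\cA$ on the side $\theta<\Theta(t)$. By Lemma \ref{monot}, $\partial_\theta u\le0$ for $0<\theta<\pi/2$.

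\begin{lem}\label{limit}
The limit $\theta_0=\Theta(0+)$ exists, and $\theta_0<\pi/2$.
\end{lem}

\begin{proof}
\emph{Step 1. Thin tongues of $\cA$ are short.} Let $t_2$ be small. Suppose that $\Theta>\theta_1$ on $(t_1,t_2)$ and $\Theta(t_2)=\theta_1$. Assume that either $\Theta(t_1)=\theta_1$, or $t_1=0$ and $u^+$ vanishes on the equator. Put
\[
\theta_2=\sup_{(t_1,t_2)}\Theta,\qquad F(\theta)=\int_{t_1}^{t_2}u^+(\theta,t)\,dt .
\]
We claim that
\begin{equation}\label{tongue}
\theta_2-\theta_1\le CF(\theta_1)^{1/4}.
\end{equation}

For $\theta_1<\theta<\pi/2$, the function $U=u^+\chi_{\{t_1<t<t_2\}}$ is continuous. The distribution $(\partial_\theta^2+\partial_t^2+\lambda)U$ is a nonnegative measure, and it dominates $c\sqrt t\,\cH^1$ on $\gamma\cap\{t_1<t<t_2\}$. For $\theta_1<\theta<\theta_2$, let $t^*(\theta)$ be the largest $t<t_2$ with $\Theta(t)=\theta$. Integration in $t$ gives $F''+\lambda F\ge c\sqrt{t^*}$ in the sense of distributions. Also $F\le Ct^*$. As $t_2$ is small, it follows that $F''\ge c\sqrt F$ on $(\theta_1,\theta_2)$.

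On this interval $F$ is positive and nonincreasing, and $F(\theta_2)=0$. Multiplying by $F'$ and integrating up to $\theta_2$ gives $-F'\ge cF^{3/4}$. This proves \eqref{tongue}.

\emph{Step 2.} Suppose that $\Theta$ has no limit. Take $\theta_1$ strictly between its lower and upper limits. Then there are intervals $(t_1,t_2)$ as in Step 1 with $t_2\to0$ and $\theta_2-\theta_1$ bounded below. Since $F(\theta_1)\le Ct_2$, this contradicts \eqref{tongue}.

\emph{Step 3.} Suppose that $\theta_0=\pi/2$. Then the equator lies in $\overline{T\cA}$, and we are in the detached case. Near $e_2$, the subharmonic function $u^+$ vanishes on $\{x_1=0\}$ and on $\{x_3=0\}$. Hence $u^+\le C|x_1x_3|$ there. By \eqref{ND}, $x_3^{3/2}\le C(x_1+x_3)x_3$ on $\gamma$ near $e_2$, so that $x_3\le Cx_1^2$.

Take $\theta_1=\pi/2-\ell$ and $t_1=0$, and let $t_2$ be the least $t$ with $\Theta(t)=\theta_1$. For small $\ell$ we obtain $t_2\le C\ell^2$ and $F(\theta_1)\le C\ell t_2^2\le C\ell^5$. Then \eqref{tongue} gives $\ell\le C\ell^{5/4}$, which is false as $\ell\to0$.
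\end{proof}

We next blow up $u$ at points $z\in\Sp$ with $u(z)=0$, where the NTA property is not yet known. The zero sets of $u^\pm$ in $\Sp$ are finite unions of nondegenerate continua, so Beurling's estimate gives a scale-invariant H\"older bound. Bounded rescalings of $u$ at $z$ therefore subconverge locally uniformly and, by \eqref{energy}, in $W^{1,2}_{\rm loc}$. The functions $\chi$ subconverge weakly-$*$ to some $\chi_\infty$ with values in $[0,1]$. If \eqref{S} holds near $z$, the homogeneity and growth statements of Lemma \ref{blow} remain valid, with the same proofs.

Since $u$ is homogeneous, each limit $v$ is invariant along $z$. For $z$ on the equator we write $v=v(s,t)$, where $s$ points towards increasing longitude and $t$ is vertical. Where $v$ satisfies \eqref{S} with weight zero, that identity says exactly that the Hopf differential
\[
H=(\partial_sv-i\partial_tv)^2
\]
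is holomorphic in $s+it$.

We shall also use the following choice of scales. Let $z$ be on the equator, and suppose that $h(r)\ge cr^\kappa$ for some $\kappa<3/2$ and all small $r$. Then there are $r_k\to0$ with $h(4r_k)\le16h(r_k)$. Along a subsequence,
\begin{equation}\label{scales}
u(z+r_kx)/h(r_k)\to v\not\equiv0\quad\text{locally in }B_4,\qquad\text{with limit weight }0 .
\end{equation}

\begin{prop}\label{pi4}
We have $\theta_0=\pi/4$. In particular, the coupled case holds.
\end{prop}

\begin{proof}
\emph{Step 1: $\theta_0\ne0$.} Otherwise $\overline\cA$ meets the equator only at $\pm e_1$, and $\Omega^+=\cA$. This set has eigenvalue $\lambda$, and $f\not\equiv\sqrt3$. Hence $\sup f>\sqrt3$. So near $e_1$ the set $\cA$ contains a sector of opening greater than $2\pi/3$.

As $u^+$ is positive and superharmonic in this spherical sector, $h(r)\ge cr^\kappa$ at $z=e_1$ for some $\kappa<3/2$. Take $v$ as in \eqref{scales}. Near $e_1$, identity \eqref{S} holds off the ray through $e_1$. Thus $H$ is holomorphic in a punctured disc. It vanishes for $t<0$, and hence everywhere. So $v\equiv0$, a contradiction.

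Therefore $0<\theta_0<\pi/2$. Then $e_1\in E$, and we are in the coupled case.

\emph{Step 2: a jump along the equator.} Suppose that $\theta_0\neq\pi/4$. Let $I$ be the open arc of the equator between $\theta_0$ and $\pi/2-\theta_0$, and let $z$ be its endpoint at $\theta_0$. Near each point of $I$, the interface is the equator, with different phases above and below. The other points of the equator near $z$ are interior to one phase. A lower half-neighborhood of $z$ also lies in one phase.

On $I$, the functions $g_\pm(\theta)=\partial_3u(\theta,0\pm)$ are both positive if $\theta_0>\pi/4$, and both negative if $\theta_0<\pi/4$. The harmonic function $\partial_\theta u\le0$ vanishes on $I$. It does not vanish identically in either phase, since the phases are not axisymmetric. By Hopf's lemma, $g_+$ is strictly decreasing and $g_-$ is strictly increasing. The symmetry $u\circ T=-u$ gives $g_+(\pi/4)=g_-(\pi/4)$.

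In both cases, therefore, $|g_+|$ decreases and $|g_-|$ increases as $\theta$ moves from $\pi/4$ to $\theta_0$. Their limits $P_\pm$ satisfy
\begin{equation}\label{jump}
0\le P_+<P_-\le\infty .
\end{equation}

\emph{Step 3: the jump cannot end.} Hopf's lemma in the lower half-ball gives $h(r)\ge cr$ at $z$. Take $v$ as in \eqref{scales}, with $r_k/h(r_k)\to c_0\in[0,\infty)$. The arc $I$ becomes a radius $L$ of the disc. The function $v$ vanishes on $L$, and $H$ is holomorphic in the disc slit along $L$.

Let $X$ be supported near $z$, and suppose that its support meets $\{x_3=0\}$ only in the cone over $I$. Then (A2) gives
\[
\int_{\{x_3>0\}}\big(|\nabla u|^2\dv X-2\nabla u\cdot DX\,\nabla u+\chi\dv(x_3X)\big)=\int_{\{x_3=0\}}|\partial_3u(\cdot,0+)|^2X_3 .
\]
Rescale and pass to the limit. We find that the function equal to $v$ for $t>0$ and to $c_0P_+t$ for $t<0$ satisfies \eqref{S}, with weight zero, near the interior points of $L$. Its Hopf differential is holomorphic there, and equals $-c_0^2P_+^2$ for $t<0$.

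Hence $H\equiv-c_0^2P_+^2$ in the whole slit disc, so $|\nabla v|=c_0P_+$ a.e. As $v\not\equiv0$, we have $c_0>0$. In the lower half-ball the rescalings are harmonic, and they converge in $C^1$ up to the interior of $L$. This gives $|\nabla v|=c_0P_-$ on the lower side of $L$. So $P_+=P_-$, contrary to \eqref{jump}.
\end{proof}

Thus $\Gamma\cap\Sp$ consists of eight copies of $\gamma$, joined at the four tips and at the four reflections of $p$.

\begin{prop}\label{regp}
The point $p$ is regular.
\end{prop}

\begin{proof}
\emph{Step 1: the equation holds across the ray through $p$.} The rotation $T$ preserves balls centered on this ray and exchanges $u^\pm$. The formula of \cite{ACF} therefore gives $\int_{B_r}|\nabla u|^2\le Cr^3$ for such balls near $p$. The energy within distance $\rho$ of the ray is then $O(\rho^2)$, and a cutoff extends \eqref{S} across it.

Property (C) holds off the ray by Lemma \ref{ball}, since the phases are Lipschitz there. Suppose that a function as in (C) touches $u$ from below at a point $x^0$ of the ray. Then $\beta_+>\beta_-$, and $e=\nabla\Phi(x^0)$ is orthogonal to $p$. By symmetry,
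\[
0=u(x^0+\tau e)+u(x^0-\tau e)\ge(\beta_+-\beta_-)|e|^2\tau-o(\tau)\qquad\text{as }\tau\downarrow0,
\]
which is impossible. The same applies to $-u$. So (C) holds near $p$.

\emph{Step 2: $h(r)/r^{3/2}$ is unbounded.} Suppose not. Then every limit $v$ of $r^{-3/2}u(p+rx)$ is $\frac32$-homogeneous, odd in $(s,t)$, and nonincreasing in $s$.

Suppose that $v\not\equiv0$. The components of $\{v\ne0\}$ are sectors of $120^\circ$. By oddness there is one positive sector and an opposite negative one, separated by sectors on which $v=0$. By monotonicity, the closure of the positive sector contains the negative $s$-axis. So one of its edges lies in $\{t\le0\}$. Identity \eqref{S} shows that $\chi_\infty$ is locally constant in the interior of $\{v=0\}\setminus\{t=0\}$. It then gives $|\nabla v|^2=t(1-\chi_\infty)\le0$ on that edge, where $\chi_\infty$ is the value outside the sector. This contradicts Hopf's lemma.

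Hence all limits vanish, and $\sup_{B_r(p)}|u|=o(r^{3/2})$. By \eqref{ND}, $x_3=o(|x-p|)$ on $\gamma$. So near $p$, the sector of opening $150^\circ$ about the positive $t$-axis lies in one phase. On its axis $|u|\ge cr^{6/5}$, a contradiction.

\emph{Step 3.} By Lemma \ref{blow}(b), there is an odd limit $v\not\equiv0$ with weight zero and $|v|\le C(1+|x|)^{3/2}$. Its Hopf differential is entire and even, and the mean of $|H|$ over a disc of radius $R$ is $O(R)$. So $H$ is a nonzero constant, and $\nabla v=\pm e$ a.e.\ for a fixed $e\ne0$. Each component of $\{v\ne0\}$ is then a half-plane, and $\{v=0\}$ is a null set. Since $v$ is odd, it is linear. Proposition \ref{flat} now shows that $p$ is regular.
\end{proof}

\subsection{Proof of Theorem B}

Near a point of $\gamma$, the function $u$ is a variational solution with Lipschitz phases. By Theorem A its singular set there is discrete. This set is also invariant under dilations, so it is empty.

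It remains to treat the tip $z$. Near $z$, the half-space $\{x_2<f(0)x_3\}$ lies in $\Omega^+$. Hence $u^-\le C|x-z|$, and $\Delta u^-(B_r(z))\le Cr^2$. We have $a\le b+\sqrt{x_3}$, and the monotonicity of $\gamma$ gives $\cH^2(\Gamma\cap B_r(z))\le Cr^2$. The ray through $z$ has zero capacity, so it carries no mass. Thus $\Delta u^+(B_r(z))\le Cr^2$.

Since $u^+(z)=0$, the spherical means of $u^+$ about $z$ are $O(r)$. By subharmonicity, $|u|\le C|x-z|$. The energy within distance $\rho$ of the ray is therefore $O(\rho^2)$, and \eqref{S} extends across the ray.

By Lemma \ref{blow}(a), every limit $v$ of $u(z+rx)/r$ is $1$-homogeneous. By Hopf's lemma it is positive in the half-space above. As in Lemma \ref{ball}, it vanishes on the boundary plane. Since $\partial_2v\le0$, we have $v\le0$ on the other side of this plane.

Suppose that points of $\gamma$ approach the tip within a sector $y_2-f(0)\ge cy_1$, with $c>0$. Then \eqref{ND} produces a limit which is positive somewhere on that other side, a contradiction. So $f(y_1)-f(0)=o(y_1)$. The two monotone arcs which meet at the tip thus form a chord-arc curve, and both phases are NTA near $z$. Theorem A and dilation invariance show that $z$ is regular.

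Together with Proposition \ref{regp}, this shows that $\Gamma\cap\Sp$ is a compact, connected analytic curve, and hence a Jordan curve. The cone over it is the image of a plane under a bi-Lipschitz map of $\R^3$. Since $\nabla u$ is locally bounded, \eqref{S} holds across the origin. So $u$ is a variational solution in $\R^3$.

The two-sided bound on $|\nabla u|^2$ follows from Hopf's lemma and the identity $x\cdot\nabla u=\frac32u$. In particular the origin is singular. Assertion (2) follows from the construction and Lemma \ref{monot}. \qed

\appendix

\section{Definitions and known results}

A domain is \emph{NTA} if it satisfies two conditions, uniformly at all small scales \cite{JK}. First, every ball centered on its boundary contains a ball of comparable radius in the domain, and another in the complement. Second, any two points at distance at least $\eps$ from the boundary and at most $2^k\eps$ from each other are joined by a Harnack chain of length $O(k)$. For the unbounded limits below, these conditions hold at all scales.

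\medskip\noindent
{\bf(A1)} (\cite{JK,KT}) Let $w$ be positive and harmonic in an NTA domain $\Omega$ near $x^0\in\partial\Omega$, and let $w$ vanish on $\partial\Omega$ there. Then $w$ satisfies a scale-invariant H\"older estimate. Moreover $\sup_{B_{2r}(x^0)}w\le C_c\,w(y)$ whenever $y\in\Omega$, $|y-x^0|\le r$ and $\dist(y,\partial\Omega)\ge cr$.

Dilations of two complementary NTA domains about a boundary point subconverge, locally in the Hausdorff distance and in $L^1$, to complementary unbounded NTA domains. The normalized dilations of $w$ subconverge to a positive harmonic function in the limit domain, vanishing on its boundary.

\medskip\noindent
{\bf(A2)} (Dahlberg, Jerison--Kenig; see \cite{K}) Suppose that $\Omega$ is Lipschitz, with inner normal $\nu$, and extend $w$ by zero. Then $\nabla w$ has nontangential limits in $L^2_{\rm loc}(\partial\Omega)$, and $\Delta w=|\nabla w|\,\cH^{n-1}\lfloor\partial\Omega$. For $X$ supported near $x^0$,
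\[
\int_\Omega\big(|\nabla w|^2\dv X-2\nabla w\cdot DX\,\nabla w\big)=\int_{\partial\Omega}|\nabla w|^2X\cdot\nu .
\]
For an eigenfunction on the sphere with eigenvalue $\Lambda$, the first term is replaced by $(|\nabla w|^2-\Lambda w^2)\dv X$.

\medskip\noindent
{\bf(A3)} (\cite[Theorem 1.3 of the arXiv version]{DFS}) Let $u$ be a Lipschitz viscosity solution of \eqref{P} in $B_1$, with $q\ge q_0>0$. There is $\delta>0$, depending on $n$, $q_0$, $\|q\|_{C^{0,1}}$ and the Lipschitz constant of $u$, with the following property. If
\[
\{x\cdot e\le-\delta\}\subset\{u\le0\}\subset\{x\cdot e\le\delta\}\quad\text{in }B_1
\]
for a unit vector $e$, then the free boundary is $C^{1,\alpha}$ in $B_{1/2}$.

\medskip\noindent
{\bf(A4)} (\cite{KNS}) If $\Gamma$ is $C^{1,\alpha}$ and \eqref{P} holds classically with slopes $a,b>0$, then $\Gamma$ and $u^\pm$ are analytic. Indeed, the partial hodograph transform gives an analytic elliptic transmission problem of conormal type. Its boundary symbol is a nonzero multiple of $(a^2+b^2)|\xi|$, whatever the sign of $q$. Difference quotients and Schauder estimates give smoothness, and Morrey's theorem gives analyticity.

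\medskip\noindent
{\bf(A5)} (\cite[Proposition 7.3]{FRS}, a form of the Almgren--White stratification) Let $S\subset\R^n$, $M:S\to\R$ and $d\geq 1$. Suppose that for each $x\in S$ and $\eps>0$ there is $\rho>0$ with the following property: for every $r<\rho$, the set $\{y\in S\cap \overline{B_r}(x):|M(y)-M(x)|\le\rho\}$ lies within distance $\eps r$ of some $d$-plane through $x$. Then $S$ has Hausdorff dimension at most $d$.

\section{Instability of the Stokes wedge}

The mechanism behind the next lemma is the oscillatory mode of the Stokes corner found by Longuet-Higgins and Fox \cite{LHF}. We need a variation which also respects the monotonicity constraint.

\begin{lem}\label{wedge}
The function $f\equiv\sqrt3$ is not a minimizer of \eqref{min}.
\end{lem}

\begin{proof}
Write $x=(\cos\vartheta,\varrho\sin\psi,\varrho\cos\psi)$ with $\varrho=\sin\vartheta$. Unmarked integrals below are over $0<\vartheta<\pi$. Let $\sigma$ be a small, Lipschitz, nonincreasing function of $\varrho$, and put
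\[
\psi_0=\tfrac\pi3+\tfrac23\arcsin\sigma,\qquad V=\cos\tfrac{3\psi}2+\sigma,\qquad U=\varrho^{3/2}V\chi_{\{|\psi|<\psi_0\}} .
\]
As $\vartheta$ decreases from $\pi/2$ to $0$, both $y_1=\cot\vartheta/\cos\psi_0$ and $y_2=\tan\psi_0$ are nondecreasing. So $\{|\psi|<\psi_0\}=\cA_f$ for a nondecreasing $f$ with $f(0)>0$.

Since $(\Delta_\Sp+\lambda)\varrho^{3/2}=\frac94\varrho^{-1/2}$ and $V_{\psi\psi}+\frac94V=\frac94\sigma$, we have
\begin{align*}
Q:=\int_\Sp\big(|\nabla_\Sp U|^2-\lambda U^2\big)
&=\int\!\!\int_{-\psi_0}^{\psi_0}\Big(\varrho^4V_\vartheta^2+\varrho^2\big(V_\psi^2-\tfrac94V^2\big)\Big)\,d\psi\,d\vartheta\\
&=\int\Big(2\psi_0\varrho^4\sigma_\vartheta^2-\varrho^2\big(3\sigma+\tfrac{3\pi}2\sigma^2+O(|\sigma|^3)\big)\Big).
\end{align*}
Also
\[
\int_{\cA_f}x_3=\int2\varrho^2\sin\psi_0=\int\varrho^2\Big(\sqrt3+\tfrac23\sigma-\tfrac{2\sqrt3}9\sigma^2+O(|\sigma|^3)\Big).
\]

Let $\zeta=\min\{\varrho^{-3/2},N\}-c_N$, with $c_N$ chosen so that $\int\varrho^2\zeta=0$. The constants $c_N$ are bounded. As $N\to\infty$,
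\[
J:=\int\varrho^2\zeta^2\to\infty,\qquad\frac1J\int\varrho^4\zeta_\vartheta^2\to\frac94 .
\]
Fix $N$ such that $\frac{2\pi}3\int\varrho^4\zeta_\vartheta^2\le(\frac{3\pi}2+1)J$. Take $\sigma=\eps\zeta+\eps^2c$, where $c\int\varrho^2=J/2$. Then
\[
Q\le-\tfrac12J\eps^2+O(\eps^3),\qquad
G(f)-G(\sqrt3)=2\Big(\tfrac13-\tfrac{2\sqrt3}9\Big)J\eps^2+O(\eps^3).
\]
Both quantities are negative for small $\eps>0$. So $f$ satisfies the constraints in \eqref{min}, and $G(f)<G(\sqrt3)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} D. R. Adams and L. I. Hedberg, \emph{Function Spaces and Potential Theory}, Springer, 1996.

\bibitem{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman, Variational problems with two phases and their free boundaries, \emph{Trans. Amer. Math. Soc.} 282 (1984).

\bibitem{AFT} C. J. Amick, L. E. Fraenkel and J. F. Toland, On the Stokes conjecture for the wave of extreme form, \emph{Acta Math.} 148 (1982).

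\bibitem{BET} M. Badger, M. Engelstein and T. Toro, Structure of sets which are well approximated by zero sets of harmonic polynomials, \emph{Anal. PDE} 10 (2017).

\bibitem{C} L. A. Caffarelli, A Harnack inequality approach to the regularity of free boundaries. Part I, \emph{Rev. Mat. Iberoamericana} 3 (1987).

\bibitem{CWW1} R. M. Chen, S. Walsh and M. H. Wheeler, Global bifurcation for monotone fronts of elliptic equations, arXiv:2005.00651.

\bibitem{CWW2} R. M. Chen, S. Walsh and M. H. Wheeler, Extreme internal waves: gravity currents and overturning fronts, arXiv:2511.05329.

\bibitem{DPSV} G. De Philippis, L. Spolaor and B. Velichkov, Regularity of the free boundary for the two-phase Bernoulli problem, \emph{Invent. Math.} 225 (2021).

\bibitem{DS} D. De Silva, Free boundary regularity for a problem with right hand side, \emph{Interfaces Free Bound.} 13 (2011).

\bibitem{DFS} D. De Silva, F. Ferrari and S. Salsa, Two-phase problems with distributed sources: regularity of the free boundary, \emph{Anal. PDE} 7 (2014); arXiv:1210.7226.

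\bibitem{DJ} L. Du and F. Ji, Singular and regular analysis for the free boundaries of two-phase inviscid fluids in gravity field, arXiv:2502.00720.

\bibitem{DPY} L. Du, Y. Pu and C. Yang, Nonexistence of cusp singularities for gravity waves of extreme form, arXiv:2611.11776.

\bibitem{DZ} L. Du and Y. Zhao, Free boundary problem for two-dimensional ElectroHydroDynamic equations with a gravity field, arXiv:2601.01717.

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, Generic regularity of free boundaries for the obstacle problem, \emph{Publ. Math. IH\'ES} 132 (2020).

\bibitem{HKM} C. Hines, J. Kolesar and P. McGrath, New homogeneous solutions for the one-phase free boundary problem, arXiv:2509.09409.

\bibitem{JK} D. Jerison and C. Kenig, Boundary behavior of harmonic functions in non-tangentially accessible domains, \emph{Adv. Math.} 46 (1982).

\bibitem{K} C. Kenig, \emph{Harmonic Analysis Techniques for Second Order Elliptic Boundary Value Problems}, CBMS 83, Amer. Math. Soc., 1994.

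\bibitem{KT} C. Kenig and T. Toro, Free boundary regularity below the continuous threshold: 2-phase problems, \emph{J. Reine Angew. Math.} 596 (2006).

\bibitem{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck, Regularity in elliptic free boundary problems I, \emph{J. Analyse Math.} 34 (1978).

\bibitem{LHF} M. S. Longuet-Higgins and M. J. H. Fox, Theory of the almost-highest wave: the inner solution, \emph{J. Fluid Mech.} 80 (1977).

\bibitem{P} P. I. Plotnikov, Justification of the Stokes conjecture in the theory of surface waves, \emph{Dinamika Sploshn. Sredy} 57 (1982).

\bibitem{VW} E. V\u arv\u aruc\u a and G. S. Weiss, A geometric approach to generalized Stokes conjectures, \emph{Acta Math.} 206 (2011).

\bibitem{W} G. S. Weiss, Partial regularity for weak solutions of an elliptic free boundary problem, \emph{Comm. Partial Differential Equations} 23 (1998).

\end{thebibliography}

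\end{document}
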